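\documentclass[11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Y}{\mathcal Y}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Lim}{\mathcal P}
\newcommand{\Err}{\mathcal E}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
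\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Mixing with arbitrary damping and degenerate noise]{Mixing for the stochastic Schr\"odinger equation in the whole space with arbitrary damping and degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unique ergodicity and stretched exponential mixing in the energy space for the damped stochastic nonlinear Schr\"odinger equation in $\R^d$. For polynomial nonlinearities and smooth noise with real-analytic profiles, this holds for every positive damping and every rank of the noise, among the functions that share the symmetries of the noise. In particular, one real Brownian motion with an asymmetric profile gives mixing in all of $H^1$. For large damping, or for sufficiently non-degenerate noise, we obtain the same conclusion in every dimension and for every subcritical power, with noise of regularity only $H^1$.
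\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of the equation
\begin{equation}\label{eq:nls}
du=\big(i\Delta u+i\alpha|u|^{2\sigma}u-\lambda u\big)\,dt+Q\,dW,\qquad u:[0,\infty)\times\R^d\to\C .
\end{equation}
Here $\lambda>0$ is the damping, $\sigma>0$, and $\alpha=1$ (focusing) or $\alpha=-1$ (defocusing). The process $QW$ is a Wiener process with values in $H^1(\R^d)$.

Nguyen and Seong \cite{NS} proved that \eqref{eq:nls} mixes at every polynomial rate when $\lambda$ is large. They assume $d\le3$, noise in $H^3$, and $1/6<\sigma<3/2$ if $d=3$, and their observables are Lipschitz in $L^2$. We remove these restrictions and improve the rate. Our main point, however, is that large damping is unnecessary even when the noise has rank one. The following summary is made precise in Theorem \ref{thm:main}.

\begin{theorem}\label{thm:informal}
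Let $\sigma$ be mass-subcritical if $\alpha=1$ and energy-subcritical if $\alpha=-1$. Suppose that one of the following holds.

\textup{(A)} The damping is large.

\textup{(B)} The damping is arbitrary and sufficiently many modes are forced.

\textup{(C)} The damping is arbitrary, $\sigma$ is an integer, and the noise, of any rank, is smooth with real-analytic profiles having no common symmetry.

\noindent Then there is a unique invariant probability measure $\nu$ on $H^1$, and for every bounded Lipschitz function $f$ on $H^1$,
\[
\Big|\E f(u(t;u_0))-\int f\,d\nu\Big|\le Ce^{-ct^\beta},\qquad t\ge0,
\]
where $\beta=\beta(d,\sigma)>0$. If the profiles in \textup{(C)} have common symmetries, the same holds in the space of functions with those symmetries.
\end{theorem}

Well-posedness in $H^1$ is due to de Bouard and Debussche \cite{dBD}, and invariant measures were constructed by Ekren, Kukavica and Ziane \cite{EKZ}. On a bounded interval, Debussche and Odasso \cite{DO} proved polynomial mixing when many modes are forced. In $\R^d$, $d\le3$, uniqueness for large damping was first obtained by Brze\'zniak, Ferrario and Zanella \cite{BFZ}. Both \cite{BFZ} and \cite{NS} compare two solutions through $\int\|u\|_{L^\infty}^{2\sigma}dt$, which causes their restrictions on $d$ and $\sigma$. Case (A) includes the range $d=3$, $\sigma\le1/6$, left open in \cite{NS}.

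Two recent papers allow arbitrary damping. Nersesyan and Pan \cite{NP} treat the defocusing cubic equation on the line, with noise in $H^4$ and a number of forced modes depending on $\lambda$. They prove polynomial mixing for data in $H^2$ and uniqueness among measures carried by $H^2$, and leave uniqueness in $H^1$ open. Case (B) covers their hypotheses and settles that question. Liu, Lu and Shi \cite{LLS} prove polynomial mixing for the defocusing cubic equation on $\mathbb T^3$, for finite-rank noise whose profiles generate a dense space through the cubic term. As far as we know, (C) is the first mixing theorem for \eqref{eq:nls} in $\R^d$ with arbitrary damping and a rank of the noise that does not depend on $\lambda$.

We compare solutions using Strichartz estimates for the exponent $2\sigma+2$, so that only the energy enters. By local smoothing, the linearized time-one map is $e^{-\lambda}e^{i\Delta}$ plus a compact operator. We cancel the compact part by a finite-dimensional shift of the noise. This idea comes from the controllability method \cite{KNS,Ne} and was developed for white noise in \cite{LL,LLS}. In particular, the coupling with negative mean logarithmic growth in Lemma \ref{lem:feedback} is a version of the one in \cite[Section 3]{LLS}. The criterion of \cite{LLS} assumes that energy sublevel sets are compact in $L^2$, which fails in $\R^d$. We use instead the tightness of the long-time limit laws, and we obtain the stretched exponential rate by tracking the growth of moments.

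The main new step is to determine the directions reached by a degenerate noise. The limit laws are carried by smooth functions, a stochastic counterpart of the asymptotic smoothing in \cite{Go}. We may therefore take Lie brackets, as in \cite{BM,HM}. Products of a single profile do not suffice, since they cannot separate the points of its level sets. We use a Casimir operator of $\mathfrak{sl}_2(\R)$ to isolate the Laplacian among the brackets. We then show that the space generated by the profiles under $\Delta$ and triple products is dense in their symmetry class. This last step is related to the Laplacian algebras of Mendes and Radeschi \cite{MR}.

Section \ref{sec:main} contains the assumptions and the main theorem. Section \ref{sec:moments} gives moment bounds, irreducibility, and the properties of the limit laws. The theorem is proved in Section \ref{sec:mixing}. Appendix \ref{app:str} contains the deterministic estimates, and Appendix \ref{app:geo} the density result.

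\section{Assumptions and main results}\label{sec:main}

\subsection{The functional settings}
Let $H=L^2(\R^d;\C)$, with the real inner product $\la u,v\ra=\Re\int u\bar v$ and norm $\|\cdot\|$, and let $H^\infty=\bigcap_kH^k$. The norm of $L^p(\P)$ is written $|\cdot|_p$. The process $W$ is a cylindrical Wiener process on a separable real Hilbert space $U$, possibly finite-dimensional, with orthonormal basis $(e_j)$. The following assumption is in force throughout.

\begin{assumption}\label{ass:basic}
The operator $Q:U\to H^1$ is Hilbert--Schmidt and $d\ge1$. If $\alpha=1$, then $0<\sigma<2/d$. If $\alpha=-1$, then $\sigma>0$ and $(d-2)\sigma<2$.
\end{assumption}

Put $S(t)=e^{it\Delta}$, $F(u)=i\alpha|u|^{2\sigma}u$, and
\[
r=2\sigma+2,\qquad q=\frac{4(\sigma+1)}{d\sigma}>2,\qquad m=\frac q{q-2},\qquad \Y_T=C([0,T];H^1)\cap L^q(0,T;W^{1,r}).
\]
The pair $(q,r)$ is admissible and $H^1\subset L^r$. Derivatives of $F$ are taken over $\R$. With $\Gamma(t)=\int_0^te^{-\lambda(t-s)}S(t-s)Q\,dW(s)$, the mild form of \eqref{eq:nls} is
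\begin{equation}\label{eq:mild}
u(t)=e^{-\lambda t}S(t)u_0+\int_0^te^{-\lambda(t-s)}S(t-s)F(u(s))\,ds+\Gamma(t).
\end{equation}
Up to complex conjugation, this is the mild equation of \cite{BFZ,NS}.

\begin{proposition}[{\cite[Section 3]{dBD}; see \cite{EKZ,BFZ} for the damped equation}]
The paths of $\Gamma$ belong to $\Y_T$ for every $T$. For each $u_0\in H^1$, equation \eqref{eq:mild} has a unique global solution $u(t;u_0)$ with paths in these spaces. It is a Markov process, and It\^o's formula holds for its mass and energy.
\end{proposition}

We write $P_tf(u_0)=\E f(u(t;u_0))$. As in \cite{BFZ,NS}, we use the Lyapunov function
\[
\Phi(u)=1+\|u\|^2+\|\nabla u\|^2-\frac{\alpha}{\sigma+1}\|u\|_{L^r}^r+\kappa\|u\|^{2\sigma_d}.
\]
If $\alpha=-1$, we take $\kappa=0$ and $\sigma_d=1$. If $\alpha=1$, we take $\sigma_d=1+2\sigma/(2-\sigma d)$ and, by the Gagliardo--Nirenberg inequality, $\kappa$ so large that $\|u\|^r_{L^r}\le\frac12\|\nabla u\|^2+\frac\kappa2\|u\|^{2\sigma_d}$. In both cases $\Phi-1$ is comparable to $\|u\|_{H^1}^2+\|u\|_{L^r}^r+\kappa\|u\|^{2\sigma_d}$.

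\subsection{Unique ergodicity and mixing}
The \emph{symmetry group} $G$ of the noise consists of the pairs $(R,\omega)$, where $R$ is an isometry of $\R^d$ and $\omega\in\C$, $|\omega|=1$, such that $(Qe_j)\circ R=\omega Qe_j$ for all $j$. By pathwise uniqueness, solutions preserve the space
\[
H_G=\{u\in H:\ u\circ R=\omega u\text{ for all }(R,\omega)\in G\}.
\]
If $G$ is trivial, then $H_G=H$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass:basic}, suppose that one of the following holds.

\textup{(A)} $\lambda\ge\lambda_0$, where $\lambda_0$ is a constant depending only on $d$, $\sigma$ and $\|Q\|_{\HS(U,H^1)}$.

\textup{(B)} $\lambda>0$, and $\Ran Q$ is dense in $H$. Alternatively, $\|Q\|_{\HS(U,H^1)}+\||x|Q\|_{\HS(U,H)}\le B$, and the closure of $\Ran Q$ contains the first $N_0$ vectors of a given orthonormal basis of $H$. Here $N_0$ depends only on $d,\sigma,\lambda,B$ and the basis.

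\textup{(C)} $\lambda>0$, $\sigma$ is an integer, $Q\ne0$ is Hilbert--Schmidt into every $H^k$, and each $Qe_j$ is real-analytic on $\R^d$.

\noindent Put $H_*=H$ in cases \textup{(A)} and \textup{(B)}, $H_*=H_G$ in case \textup{(C)}, and $H^1_*=H^1\cap H_*$. Then $P_t$ has exactly one invariant probability measure $\nu$ on $H^1_*$. There are $\beta=\beta(d,\sigma)>0$ and $c,C>0$ such that
\begin{equation}\label{eq:mix}
\Big|P_tf(u_0)-\int f\,d\nu\Big|\le C\,\Phi(u_0)\,e^{-ct^\beta},\qquad t\ge0,\quad u_0\in H^1_*,
\end{equation}
for every $f$ satisfying $|f(u)-f(v)|\le\|u-v\|_{H^1}\wedge1$.
\end{theorem}

\begin{remark}
1. Case (A) implies both main theorems of \cite{NS}.

2. Case (C) covers every polynomial nonlinearity allowed by Assumption \ref{ass:basic}. These are the focusing cubic equation for $d=1$, all defocusing odd powers for $d\le2$, and the defocusing cubic equation for $d=3$.

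3. Let $U=\R$, so that the noise is $g(x)\,dW(t)$ with one real Brownian motion. For $d=1$, $G$ is trivial exactly when $g$ is neither even nor odd about any point. For $d\le3$, it is trivial for $g=\sum_{j=0}^d(j+1)e^{-|x-x_j|^2}$ with $x_0,\dots,x_d$ affinely independent. For $g=e^{-|x|^2}$, the theorem gives mixing for radial data.
\end{remark}

\begin{remark}
We do not obtain the exponential rate $\beta=1$. Also, if $G$ is nontrivial and $\lambda$ is small, case (C) makes no claim about data outside $H_G$.
\end{remark}

\section{Moment estimates}\label{sec:moments}

The constants $c,C$ may change from line to line. A constant is called \emph{uniform} if it depends only on $d$, $\sigma$, an upper bound for $\|Q\|_{\HS(U,H^1)}$ and a positive lower bound for $\lambda$. We write $B_R=\{u\in H^1_*:\|u\|_{H^1}\le R\}$.

The first lemma is the usual energy estimate, with the dependence on the order of the moment made explicit.

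\begin{lemma}\label{lem:mom}
Let $\theta=1/\max(\sigma+1,\sigma_d)$. There is a uniform $C$ such that, for $p\ge1$,
\[
|\Phi(u(t))|_p\le e^{-\lambda t/2}\Phi(u_0)+Cp^{1/\theta},\qquad \Big|\sup_{t\le1}\Phi(u(t))\Big|_p\le Cp^{1+1/\theta}\Phi(u_0).
\]
\end{lemma}

\begin{proof}
The Hamiltonian part of \eqref{eq:nls} conserves $\Phi$. The damping contributes
\[
-2\lambda\big(\|u\|^2+\|\nabla u\|^2-\alpha\|u\|^r_{L^r}+\kappa\sigma_d\|u\|^{2\sigma_d}\big)\le-\lambda(\Phi-1).
\]
By H\"older's inequality and $H^1\subset L^r$, the It\^o correction is at most
\[
C\big(1+\|u\|_{L^r}^{2\sigma}+\kappa\|u\|^{2\sigma_d-2}\big)\le C\Phi^{1-\theta}.
\]
Likewise, the quadratic variation has density at most
\[
C\big(\|u\|_{H^1}^2+\|u\|_{L^r}^{4\sigma+2}+\kappa\|u\|^{4\sigma_d-2}\big)\le C\Phi^{2-\theta}.
\]
Hence the drift of $\Phi^p$ is at most
\[
-p\lambda\Phi^p+(\lambda+C)p^2\Phi^{p-\theta}\le-\tfrac12p\lambda\Phi^p+\tfrac12p\lambda(Cp)^{p/\theta}.
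\]
After localization, this gives the first bound. The second follows from the first and the Burkholder--Davis--Gundy inequality, whose constant is at most $Cp$.
\end{proof}

Next we show that all bounded data can be brought near the origin by the same noise.

\begin{lemma}\label{lem:irr}
Given $R,\delta>0$, there are an integer $T$ and an event of positive probability, determined by $W|_{[0,T]}$, with the following property. For each $u_0\in B_R$, we have $u(T;u_0)\in B_\delta$ almost surely on this event.
\end{lemma}

\begin{proof}
The solution $u^0$ with $\Gamma=0$ satisfies $\frac d{dt}\Phi\le-\lambda(\Phi-1)$. So $u^0(T)\in B_{\delta/2}$ for some $T=T(R,\delta)$. Suppose $\|\Gamma\|_{\Y_T}\le\eta\le1$. As long as $\|u-u^0\|_{H^1}\le1$, Lemma \ref{lem:stab} gives $\|u-u^0\|_{H^1}\le C(R,T)\eta^\gamma$. For small $\eta$, this bound therefore holds on all of $[0,T]$ and is less than $\delta/2$. Finally, $\Gamma$ is a centered Gaussian element of the separable Banach space $\Y_T$, so $\P(\|\Gamma\|_{\Y_T}\le\eta)>0$.
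\end{proof}

Let $\Lim$ be the set of \emph{limit laws}. These are the weak limits, as measures on $H$, of the laws of $u(t_j;u_0^j)$, where $t_j\to\infty$ and $(u_0^j)$ is bounded in $H^1_*$.

\begin{lemma}\label{lem:limit}
All $H^1$ moments are bounded on $\Lim$, and $P_t^*\Lim=\Lim$ for $t\ge0$. For each $\eps>0$ there is a set $\K_\eps$, compact in $H$ and bounded in $H^1_*$, such that $\mu(\K_\eps)\ge1-\eps$ for all $\mu\in\Lim$. For any such set, any $H$-open set $O\supset\K_\eps$ and any $R$,
\begin{equation}\label{eq:enter}
\limsup_{t\to\infty}\sup_{u_0\in B_R}\P(u(t;u_0)\notin O)\le\eps .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_L=\chi(\cdot/L)$, $L\ge1$, where $\chi$ is a smooth cutoff that vanishes on $|x|\le1$ and equals $1$ on $|x|\ge2$. We have $\la\chi_L^2u,F(u)\ra=0$ and $|\la\chi_L^2u,i\Delta u\ra|\le C\Phi(u)/L$. It\^o's formula and Lemma \ref{lem:mom} give
\begin{equation}\label{eq:tail}
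\E\|\chi_Lu(t)\|^2\le e^{-2\lambda t}\|\chi_Lu_0\|^2+\frac CL\big(1+e^{-\lambda t/2}\Phi(u_0)\big)+C\|\chi_LQ\|_{\HS(U,H)}^2 .
\end{equation}
By Lemma \ref{lem:mom} and Rellich's theorem, every sequence of laws as in the definition of $\Lim$ is tight in $H$. By Fatou's lemma, the $H^1$ moments are bounded on $\Lim$, and $\int\|\chi_Lu\|^2d\mu\to0$ uniformly on $\Lim$ as $L\to\infty$. So we may take
\begin{equation}\label{eq:K}
\K_\eps=\{u\in B_{R_0}:\|\chi_{L_j}u\|\le1/j\text{ for all }j\ge1\},
\end{equation}
with $R_0$ and the $L_j$ large. The portmanteau theorem gives \eqref{eq:enter}.

If $f$ is bounded and Lipschitz on $H$, Lemmas \ref{lem:mom} and \ref{lem:stab} show that $P_tf$ is continuous for the $H$ norm on each $B_R$. Hence, if the laws of $u(t_j;u_0^j)$ converge to $\mu$, those of $u(t_j+t;u_0^j)$ converge to $P_t^*\mu$. Thus $P_t^*\Lim\subset\Lim$. Applying this to a convergent subsequence at the times $t_j-t$ gives the reverse inclusion.
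\end{proof}

When $\sigma$ is an integer we have $d\le3$ and $r\ge4$, and
\begin{equation}\label{eq:sup}
\|u\|_{L^\infty}^{2\sigma-1}\le C\|u\|_{H^1}^{2\sigma-2}\|u\|_{W^{1,r}}.
\end{equation}
For $\sigma=1$ this is the Sobolev embedding. For $\sigma\ge2$ we have $d\le2$, and it follows by interpolating between $W^{1,r}$ and $L^p\supset H^1$ with $p$ large.

\begin{lemma}\label{lem:smooth}
In case \textup{(C)}, all moments of all Sobolev norms are bounded on $\Lim$. Consequently, we may and do choose $\K_\eps\subset H^\infty$.
\end{lemma}

\begin{proof}
Assume that all $H^s$ moments are bounded on $\Lim$, for some $s\ge1$. We prove the same for $s'=s+1/200$.

Let $u$ have initial law $\mu\in\Lim$, so that every $u(t)$ has its law in $\Lim$. We write $\Xi$ for any random variable whose moments are all bounded independently of $\mu$. The following norms on $[0,1]$ are of this type: $\|u\|_{L^pH^s}$ for $p<\infty$, by hypothesis; $\|u\|_{\Y_1}$, by Lemma \ref{lem:stab}; and $\|u\|_{C^{1/3}H^{-1}}$, by the equation.

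Let $\|\phi\|=1$, with $\hat\phi$ supported in $|\xi|\ge N\ge1$, and put $\phi(t)=S(t-1)\phi$. Let $P_{\le N}$ denote a smooth frequency cutoff, and put $u_{\rm lo}=P_{\le cN}u$. We claim that
\begin{equation}\label{eq:bil}
\|v\,\phi(\cdot)\|_{L^2([0,1]\times\R^d)}\le\Xi N^{-1/120},\qquad v\in\{u,u_{\rm lo}\},
\end{equation}
with $\Xi$ independent of $\phi$ and $N$.

Summing \eqref{eq:kato} over unit cubes gives $\|a\,\phi(\cdot)\|_{L^2_{t,x}}\le CN^{-1/2}\|a\|_{H^2}$ for time-independent $a$. Put $L=N^{1/30}$ and freeze $P_{\le L}v$ on each of $n=\lceil N^{3/5}\rceil$ equal time intervals. Its contribution to \eqref{eq:bil} is then at most
\[
CL^3\|u\|_{C^{1/3}H^{-1}}\big(n^{1/2}N^{-1/2}+n^{-1/3}\big)\le\Xi N^{-1/10}.
\]
For the rest, Bernstein's inequality and $d/r\le3/4$ give $\|v-P_{\le L}v\|_{L^\infty}\le CL^{-1/4}\|u\|_{W^{1,r}}$. This proves \eqref{eq:bil}.

Since $F$ is a polynomial, $F(u_{\rm lo})$ is orthogonal to $\phi(t)$ if $c=c(\sigma)$ is small. Moreover $|F(u)-F(u_{\rm lo})|\le C|u-u_{\rm lo}|(|u|+|u_{\rm lo}|)^{2\sigma}$. By \eqref{eq:sup}, \eqref{eq:bil}, H\"older's inequality and $q>2$,
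\[
\int_0^1|\la F(u),\phi(t)\ra|\,dt\le CN^{-s}\int_0^1\|u\|_{H^s}\|u\|_{L^\infty}^{2\sigma-1}\big\|(|u|+|u_{\rm lo}|)\phi(t)\big\|\,dt\le\Xi N^{-s-1/120}.
\]
By duality and \eqref{eq:mild}, $\|u(1)-e^{-\lambda}S(1)u(0)\|_{H^{s'}}\le\Xi$. Summing over unit intervals, we find that the $H^{s'}$ moments of $u(n)-e^{-\lambda n}S(n)u(0)$ are bounded independently of $n$ and of $\mu$.

Given $\mu'\in\Lim$, choose for each $n$ an initial law $\mu\in\Lim$ with $P_n^*\mu=\mu'$. The random variables above then converge in law to $\mu'$, and Fatou's lemma completes the induction. For the last assertion, intersect $\K_{\eps/2}$ with sufficiently large closed balls of every $H^k$.
\end{proof}

\section{Unique ergodicity and stretched exponential mixing}\label{sec:mixing}

We first state two lemmas on couplings over one unit of time. We deduce Theorem \ref{thm:main} from them in Section \ref{sec:proof}, and prove them in Section \ref{sec:aux}.

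\subsection{One-step couplings}
Given a solution $u$ on $[0,1]$, consider the linearized equation
\[
w'=(i\Delta-\lambda+F'(u))w+Qh,\qquad h\in L^2(0,1;U).
\]
By Lemma \ref{lem:lin},
\[
w(1)=\big(e^{-\lambda}S(1)+K\big)w(0)+Ah,
\]
where $K$ is compact and $A$ is bounded.

\begin{definition}
A point $u_*\in H^1_*$ is \emph{stabilizable} if, along $u(\cdot\,;u_*)$,
\[
\E\log\Big(e^{-\lambda}+\inf_L\|K+AL\|_{H_*\to H}\Big)<-\lambda/2 .
\]
The infimum is over finite-rank operators $L:H_*\to L^2(0,1;U)$.
\end{definition}

Since $K$ is compact, this infimum equals $\|(1-\Pi_A)K\|_{H_*\to H}$, where $\Pi_A$ is the orthogonal projection onto $\overline{\Ran A}$.

A \emph{step} from $(y,y')\in H^1_*\times H^1_*$ is a pair of cylindrical Wiener processes $W$ and $W'=W+\int_0^\cdot h$ on $[0,1]$. The random shift $h\in L^2(0,1;U)$ need not be adapted. The step is \emph{synchronous} if $h=0$. Let $u,u'$ be the solutions with data $y,y'$ and noises $W,W'$. Their difference $w=u'-u$ solves
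\begin{equation}\label{eq:diff}
\partial_tw=(i\Delta-\lambda+\widetilde V)w+Qh,\qquad\widetilde V=\int_0^1F'(u+sw)\,ds .
\end{equation}
Let $\Pi_{>N}$ be the projection onto frequencies $|\xi|>N$, and put
\[
\zeta=\max\Big(\log\frac{\|w(1)\|}{\|w(0)\|},-\lambda\Big),\qquad\tilde\zeta=\log\big(e^{-\lambda}+\|K\Pi_{>N}\|_{H\to H}\big).
\]
If $y=y'$, we use the synchronous step and set $\zeta=-\lambda$.

By Lemma \ref{lem:lin}, $\tilde\zeta$ lies between $-\lambda$ and $-\lambda+C\sup_{t\le1}(\Phi(u)+\Phi(u'))^m$, with $C=C(d,\sigma)$. So does $\zeta$ for a synchronous step. Lemma \ref{lem:mom} then gives a uniform $C_1$ such that, in these cases,
\begin{equation}\label{eq:sync}
\E\zeta,\ \E\tilde\zeta\le-\lambda+C_1\big(\Phi(y)^m+\Phi(y')^m\big).
\end{equation}

\begin{lemma}\label{lem:feedback}
Let $u_*\in B_R$. There are $\delta,N_*,C>0$ such that the following hold whenever $y,y'\in B_R$, $\|y-u_*\|<\delta$ and $\|y'-y\|\le\delta$.

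1. $\E\tilde\zeta\le-\lambda/2$ for all $N\ge N_*$.

2. If $u_*$ is stabilizable, there is a step, depending measurably on $(y,y')$, such that
\[
\E\zeta\le-\lambda/2,\qquad|\zeta|_p\le Cp^{m(1+1/\theta)}\ \ (p\ge1),\qquad\P\big(\|h\|>C\|y'-y\|\big)\le C\|y'-y\| .
\]
\end{lemma}

\begin{lemma}\label{lem:stabilizable}
Let $\eps>0$. In cases \textup{(B)} and \textup{(C)}, every point of $\K_\eps$ is stabilizable. In the second alternative of \textup{(B)}, this requires $N_0$ large in terms of $\eps,d,\sigma,\lambda,B$ and the basis.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We construct a process $(u_k,u'_k)_{k\ge0}$ by concatenating steps. Let $\mathcal F_k$ be its history up to time $k$, and let $w_k=u_k'-u_k$. Quantities belonging to the step from $k$ to $k+1$ carry the index $k$. Each component is a Markov chain with kernel $P_1$ with respect to $(\mathcal F_k)$. We allow random initial data satisfying, for a fixed $C$,
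\begin{equation}\label{eq:moderate}
|\Phi(u_0)|_p+|\Phi(u_0')|_p\le Cp^{1/\theta},\qquad p\ge1.
\end{equation}
By Lemma \ref{lem:mom}, such a bound then holds at all times $k$, with a constant independent of $k$.

We write $\Err_n$ for any random variables such that
\[
|\Err_n|_p\le Cp^b\sqrt n,\qquad n\ge1,\quad p\ge2,
\]
where $b=2m(1+1/\theta)+1$. Put $\beta=1/(2b)$. Markov's inequality with $p=cn^\beta$, and with $p=6$, gives for each $a>0$
\begin{equation}\label{eq:err}
\P(|\Err_n|>an)\le Ce^{-cn^\beta},\qquad\E\sup_n(\Err_n-an)^+\le C .
\end{equation}
By Burkholder's inequality, a martingale starting at zero whose increments have $L^p$ norms at most $Cp^{b-1}$ is of type $\Err_n$.

\emph{Step 1: time averages.}
Let $|f|\le\Phi^{2m}$, and let $T$ be a fixed integer. For each $j<T$, the sum $\sum_{k<n}(P_jf(u_{k+1})-P_{j+1}f(u_k))$ is such a martingale. Adding over $j$ gives
\begin{equation}\label{eq:avg}
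\sum_{k<n}f(u_k)=\sum_{k<n}P_Tf(u_k)+\Err_n ,
\end{equation}
and the same holds for $u_k'$. For large $T$ we have $P_T\Phi^{2m}\le\frac12\Phi^{2m}+C$ with $C$ uniform. Hence $\Psi_k=\Phi(u_k)^m+\Phi(u_k')^m$ satisfies
\begin{equation}\label{eq:Psi}
\sum_{k<n}\Psi_k\le\sum_{k<n}\Psi_k^2\le C_2n+\Err_n ,
\end{equation}
with $C_2$ uniform.

Fix $\eps\in(0,1)$ with $4C_1C_2\sqrt\eps\le\lambda/4$. Choose $R$ such that $\K_\eps\subset B_R$ and $\P(u(t;y)\notin B_R)\le\eps$ whenever $\Phi(y)\le1/\eps$. Cover $\K_\eps$ by finitely many of the open $H$-balls given by Lemma \ref{lem:feedback}, with centers in $\K_\eps$. Let $D$ be the intersection of their union with $B_R$. Let $\delta$ be the smallest radius and $N$ the largest $N_*$.

By \eqref{eq:enter}, for large $T$ we have $P_T1_{D^c}\le3\eps$ on $\{\Phi\le1/\eps\}$. Therefore $P_T1_{D^c}\le3\eps\Phi$ on all of $H^1_*$. Let $I_k$ be the indicator of $(u_k,u_k')\notin D\times D$. Then \eqref{eq:avg} and \eqref{eq:Psi} give $\sum_{k<n}I_k\le3\eps C_2n+\Err_n$. Since $\Psi_kI_k\le\sqrt\eps\,\Psi_k^2+I_k/\sqrt\eps$, we obtain
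\begin{equation}\label{eq:out}
C_1\sum_{k<n}\Psi_kI_k\le\lambda n/4+\Err_n .
\end{equation}

\emph{Step 2: contraction in $H$.}
We choose the steps so that
\begin{equation}\label{eq:L2}
\P\big(\|w_n\|>e^{-\lambda n/8}\big)\le Ce^{-cn^\beta}.
\end{equation}
Note that $\|w_n\|\le\|w_0\|\exp\sum_{k<n}\zeta_k$ and that $\sum_{k<n}(\zeta_k-\E[\zeta_k|\mathcal F_k])=\Err_n$.

In case (A), all steps are synchronous. Take $C_1,C_2$ valid for all $\lambda\ge1$, and put $\lambda_0=\max(1,2C_1C_2)$. By \eqref{eq:sync} and \eqref{eq:Psi}, $\sum_{k<n}\zeta_k\le-\lambda n/2+\Err_n$. So \eqref{eq:L2} follows from \eqref{eq:err}.

In cases (B) and (C), the pair has two modes, and we fix $\delta'\le\min(1,\delta/2)$ below. The pair is initially \emph{waiting}. A waiting pair becomes \emph{active} as soon as $u_k,u_k'\in B_{\delta'}$. An active pair returns to waiting as soon as $\|w_k\|>\delta$. If the pair is active and lies in $D\times D$, we use the step of Lemma \ref{lem:feedback} for the first ball containing $u_k$. This is possible by Lemma \ref{lem:stabilizable}. Otherwise we use the synchronous step. The pair together with its mode is a Markov chain.

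Let $\ell_n$ count the times $k<n$ at which the pair is waiting and lies in $D\times D$. By Lemma \ref{lem:feedback}, \eqref{eq:sync} and \eqref{eq:out},
\begin{equation}\label{eq:sum}
\sum_{k<n}\zeta_k\le-\lambda n/4+C\ell_n+\Err_n ,
\end{equation}
with constants independent of $\delta'$.

Suppose first that the pair starts in $B_{\delta'}\times B_{\delta'}$. By \eqref{eq:err}, there is $C_0$, independent of $\delta'$, such that $\sup_n(\Err_n-\lambda n/4)\le C_0$ with probability at least $1/2$. Choose $\delta'$ with $2\delta'e^{C_0}\le\delta$. On this event the pair stays active forever. Indeed, at the first time $n$ of return to waiting we would have $\ell_n=0$, and \eqref{eq:sum} would give $\|w_n\|\le\delta$.

Lemma \ref{lem:irr} gives $T_0$ and $p_0>0$ such that a waiting pair in $D\times D$ becomes active within $T_0$ steps with probability at least $p_0$. By the strong Markov property, for any initial data,
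\[
\P(\ell_\infty>jT_0)\le(1-p_0/2)^j,\qquad j\ge1.
\]
Together with \eqref{eq:sum} and \eqref{eq:err}, this proves \eqref{eq:L2}.

\emph{Step 3: contraction in $H^1$.}
The part of $\nabla w_k$ with frequencies at most $N$ has norm at most $N\|w_k\|$. So, when $\|w_k\|+\|h_k\|$ is small, Lemma \ref{lem:stab} gives
\begin{equation}\label{eq:rec}
\|\nabla w_{k+1}\|\le e^{\tilde\zeta_k}\|\nabla w_k\|+\Lambda_k(\|w_k\|+\|h_k\|)^\gamma,\qquad|\log\Lambda_k|_p\le Cp^b.
\end{equation}
In all three cases, $\E[\tilde\zeta_k|\mathcal F_k]\le-\lambda/2+C_1\Psi_kI_k$. Also, \eqref{eq:out} applies to the process started at any time.

Put $a=\gamma\lambda/100$. By \eqref{eq:err}, \eqref{eq:L2}, the bound on $h$ in Lemma \ref{lem:feedback} and a union bound, the following hold for all $n/2\le k\le n$, outside an event of probability $Ce^{-cn^\beta}$:
\[
\|w_k\|+\|h_k\|\le Ce^{-\lambda n/16},\qquad\Lambda_k+\|\nabla w_k\|\le e^{an},\qquad\sum_{j=k}^{n-1}\tilde\zeta_j\le-\frac\lambda4(n-k)+an .
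\]
Iterating \eqref{eq:rec} from $k=\lceil n/2\rceil$ then gives $\|\nabla w_n\|\le Cne^{2an-\gamma\lambda n/16}$. Hence
\begin{equation}\label{eq:H1}
\E\big(\|w_n\|_{H^1}\wedge1\big)\le Ce^{-cn^\beta}.
\end{equation}

\emph{Step 4: conclusion.}
Let $y,y'\in H^1_*$, and let $f$ be as in the theorem. We claim that
\begin{equation}\label{eq:two}
|P_tf(y)-P_tf(y')|\le C(\Phi(y)+\Phi(y'))e^{-ct^\beta}.
\end{equation}
This is trivial if $t\le2$ or $\Phi(y)+\Phi(y')\ge e^{\lambda t/4}$. Otherwise, put $n=\lfloor t/2\rfloor$. By Lemma \ref{lem:mom}, the two solutions at time $t-n$ satisfy \eqref{eq:moderate} with a constant independent of $y,y',t$. We start the coupling at that time and apply \eqref{eq:H1}.

By \eqref{eq:two} and Lemma \ref{lem:mom}, the laws of $u(t;0)$ are Cauchy in the dual-Lipschitz metric over $H^1_*$. Their limit $\nu$ is invariant, since $P_t$ is Feller on $H^1$ by Lemma \ref{lem:stab}. Every invariant measure $\nu'$ integrates $\Phi$, because
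\[
\int\Phi\wedge L\,d\nu'\le\lim_{t\to\infty}\int(e^{-\lambda t/2}\Phi+C)\wedge L\,d\nu'\le C\qquad\text{for all }L.
\]
Integrating \eqref{eq:two} in $y'$ gives \eqref{eq:mix} for every invariant measure on $H^1_*$, and hence uniqueness. \qed

\subsection{Proofs of auxiliary results}\label{sec:aux}

\begin{proof}[Proof of Lemma \ref{lem:feedback}]
Let $K_*,A_*$ be the operators along $u(\cdot\,;u_*)$ with noise $W$.

1. Since $K_*$ is compact, $\|K_*\Pi_{>N}\|$ decreases to zero. So $\E\tilde\zeta<-\lambda/2$ for $y=u_*$ and some $N=N_*$. By Lemmas \ref{lem:mom}, \ref{lem:lin} and \ref{lem:stab}, $\|K-K_*\|\to0$ in probability as $\delta\to0$, uniformly in $y$. The variables $\tilde\zeta$ are bounded in $L^2(\P)$ and decrease with $N$. The claim follows.

2. Let $(\varphi_j)$ be an orthonormal basis of $L^2(0,1;U)$. The variables $\xi_j=\int_0^1\la\varphi_j,dW\ra$ are independent standard Gaussians and determine $W$. Let $L_1=0,L_2,\dots$ be a dense sequence of finite-rank operators $H_*\to L^2(0,1;U)$, each with range in the span of finitely many $\varphi_j$. By monotone convergence, for some $I$,
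\[
\E\log\Big(e^{-\lambda}+\min_{i\le I}\|K_*+A_*L_i\|\Big)<-\lambda/2 .
\]
Approximate in probability the indicator that $i$ is the first minimizer by $\chi_i(\xi)$, where $\xi=(\xi_1,\dots,\xi_n)$ and $\chi_i\in C_c^\infty(\R^n;[0,1])$. Put $L(\xi)=\sum_{i\le I}\chi_i(\xi)L_i$. Its norm is at most $\sum_{i\le I}\|L_i\|$. By dominated convergence, we can therefore arrange that
\begin{equation}\label{eq:Lxi}
\E\log\big(e^{-\lambda}+\|K_*+A_*L(\xi)\|\big)<-\lambda/2 .
\end{equation}
We take $n$ so large that every $L_i$, $i\le I$, has range in $\operatorname{span}(\varphi_1,\dots,\varphi_n)$. We identify this span with $\R^n$.

Let $w_0=y'-y\neq0$. The map $\xi\mapsto\xi+L(\xi)w_0$ is the identity outside a fixed compact set and is within $C\|w_0\|$ of the identity in $C^1$. For small $\delta$ it is a diffeomorphism. By a change of variables, it moves the standard Gaussian law by at most $C\|w_0\|$ in total variation. The maximal coupling, which is measurable in $w_0$, gives a standard Gaussian vector $\xi'$ such that
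\[
\P(\mathsf S^c)\le C\|w_0\|,\qquad\mathsf S=\{\xi'=\xi+L(\xi)w_0\}.
\]
Take $(\xi,\xi')$ independent of $(\xi_j)_{j>n}$, and define $W'$ by replacing $\xi$ with $\xi'$. This is a step with $h=\xi'-\xi$, and the bound on $h$ follows.

Let $M$ be as in Lemma \ref{lem:stab}. Both $u$ and $u'$ are driven by Wiener processes, so $|M|_p\le Cp^{1+1/\theta}$. On $\mathsf S$, equation \eqref{eq:diff} and Lemma \ref{lem:lin} give
\begin{equation}\label{eq:succ}
\zeta\le\log\big(e^{-\lambda}+\|K_{\widetilde V}+A_{\widetilde V}L(\xi)\|\big)\le CM^m.
\end{equation}
On $\mathsf S^c$ we have $\zeta\le CM+\log(1/\|w_0\|)$. Since $\|w_0\|^{1/p}\log(1/\|w_0\|)\le p$, the bound on $|\zeta|_p$ follows.

Finally, let $\delta\to0$. Then $\P(\mathsf S)\to1$. By Lemmas \ref{lem:lin} and \ref{lem:stab}, $(K_{\widetilde V},A_{\widetilde V})\to(K_*,A_*)$ in operator norm, in probability, uniformly in $y,y'$. By \eqref{eq:Lxi}, \eqref{eq:succ} and uniform integrability, $\E\zeta\le-\lambda/2$ for small $\delta$.
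\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stabilizable} in case \textup{(B)}]
For $e\in U$ we have $A(s^{-1}1_{[1-s,1]}e)\to Qe$ as $s\to0$. Hence $\overline{\Ran A}\supset\Ran Q$, which settles the first alternative.

In the second alternative, the set \eqref{eq:K} can be chosen to depend only on $\eps,d,\sigma,\lambda,B$. Consider all solutions on $[0,1]$ with $u_0\in\K_\eps$ and with $Q$ subject to the bound $B$. They are bounded in probability in $C([0,1];H^1)\cap C^{1/3}([0,1];H^{-1})$. By \eqref{eq:tail}, their time marginals are tight in $H$. So their laws are tight in $C([0,1];L^r)$. By Lemma \ref{lem:lin}, the laws of $K$ are tight in the space of compact operators.

Let $\pi_n$ project onto the first $n$ basis vectors. It follows that $\|(1-\pi_n)K\|\to0$ in probability, uniformly in $u_0$ and $Q$. Since $\|(1-\Pi_A)K\|\le\|(1-\pi_{N_0})K\|$ and $\log(e^{-\lambda}+\|K\|)$ is bounded in $L^2(\P)$, the claim follows.
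\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:stabilizable} in case \textup{(C)}]
Let $\G$ be the smallest complex subspace of $H^\infty$ that contains all $Qe_j$ and is closed under the operations
\begin{equation}\label{eq:ops}
h\mapsto\Delta h,\qquad(h_1,h_2,h_3)\mapsto h_1\bar h_2h_3 .
\end{equation}
Its elements are real-analytic and its symmetry group is $G$. By Proposition \ref{prop:dense}, it is dense in $H_G$. For data in $H^1_*$, the operator $K$ preserves $H_G$. By Lemma \ref{lem:smooth}, it is therefore enough to prove that, for $u_0\in H^\infty$,
\begin{equation}\label{eq:range}
\overline{\Ran A}\supset\G\quad\text{almost surely.}
\end{equation}

\emph{Step 1: brackets.}
By \eqref{eq:sup}, $u\in L^{2\sigma}(0,1;L^\infty)$. The estimate $\|F(u)\|_{H^k}\le C\|u\|_{L^\infty}^{2\sigma}\|u\|_{H^k}$ then propagates regularity, so $u\in C([0,1];H^\infty)$.

The process $Z=QW$ is $\frac13$-H\"older in every $H^k$. It takes values in the closure $\mathcal Q$ of $\Ran Q$ in $H^\infty$. For fixed $t$, the variables
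\[
2^{n/2}\big(Z(t+2^{1-n})-Z(t+2^{-n})\big),\qquad n\ge1,
\]
are independent and have the same law, whose support is $\mathcal Q$. So almost surely, for every rational $t$, each point of $\mathcal Q$ is a cluster point of this sequence. In particular, a continuous linear functional $l$ on $H^\infty$ with $l(Z(t+s)-Z(t))=O(s^{2/3})$ vanishes on $\mathcal Q$. This is a form of the true roughness of \cite{FS}. We fix a path with all these properties.

Let $p_1\perp\Ran A$, and put $X(u)=(i\Delta-\lambda)u+F(u)$. Let $p\in C([0,1];H)\cap C^1([0,1];H^{-2})$ solve the adjoint equation
\[
\partial_tp=-DX(u)^*p,\qquad p(1)=p_1.
\]
Then $Q^*p=A^*p_1=0$. Consider polynomial vector fields on $H^\infty$ with continuous real-multilinear coefficients, and the bracket $[Y,Y']=DY'\,Y-DY\,Y'$. Define
\[
\mathcal I=\{Y:\ \la p(t),Y(u(t))\ra=0\text{ for all }t\in[0,1]\}.
\]
This space contains the constant fields $g\in\mathcal Q$. We claim that $[g,\mathcal I]\subset\mathcal I$ for $g\in\mathcal Q$, and that $[X,\mathcal I]\subset\mathcal I$.

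Let $Y\in\mathcal I$, and write $u=v+Z$, so that $\partial_tv=X(u)$. Taylor's formula gives
\[
\la p(t),DY(u(t))(Z(t+s)-Z(t))\ra=O(s^{2/3}).
\]
Thus $\la p(t),DY(u(t))g\ra=0$ for rational $t$, and by continuity for all $t$. This is the first claim. Iterating it, and using that $Y$ is a polynomial, we get $\la p(t),Y(v(t)+z)\ra=0$ for all $t$ and all $z\in\mathcal Q$. We differentiate in $t$ at fixed $z$ and then put $z=Z(t)$. This gives $[X,Y]\in\mathcal I$.

By the Jacobi identity, $\mathcal L=\{Y:[Y,\mathcal I]\subset\mathcal I\}$ is a Lie algebra, and $\mathcal J=\mathcal L\cap\mathcal I$ is an ideal in it. We have $X\in\mathcal L$. The constant fields in $\mathcal J$ form a closed real subspace $\CC$ of $H^\infty$ containing $\mathcal Q$. Every linear field in $\mathcal L$ maps $\CC$ into itself.

For $g,h\in\CC$, we bracket $X$ once with $h$ and then $0$, $2\sigma-1$ or $2\sigma$ times with $g$. This shows that $\mathcal J$ contains the fields
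\begin{equation}\label{eq:fields}
u\mapsto i\Delta h+F'(u)h,\qquad u\mapsto F''(g)[u,h],\qquad u\mapsto F'(g)h .
\end{equation}

\emph{Step 2: products.}
Fix a nonzero profile $g=Qe_j$. Put $\rho=|g|^2$, $O=\{\rho>0\}$ and $e=g/|g|$ on $O$. Below, $\chi$ and $\chi_1$ denote real functions in $C_c^\infty(0,\infty)$. Since $\rho\to0$ at infinity, $\chi(\rho)\in C_c^\infty(O)$.

For a real function $a$,
\[
F'(g)(ag)=i\alpha(2\sigma+1)\rho^\sigma ag,\qquad F'(g)(iag)=-\alpha\rho^\sigma ag .
\]
By \eqref{eq:fields}, $\CC$ contains $P(\rho^{2\sigma})g$ and $i\rho^\sigma P(\rho^{2\sigma})g$ for every real polynomial $P$. Since $\CC$ is closed, the same holds for every smooth $P$. Hence $\omega\chi(\rho)e\in\CC$ for all $\omega\in\C$.

Suppose that $a\in C_c^\infty(O;\C)$ and that both $ae$ and $iae$ lie in $\CC$. Choose $\chi_1(\rho)=1$ on $\supp a$. For $|\omega|=1$, a direct computation gives
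\[
F''(\omega\chi_1(\rho)e)[u,\omega ae]=i\alpha\sigma\Big(2(\sigma+1)(\Re a)\,u+\omega^2\big((\sigma+1)a+(\sigma-1)\bar a\big)e^2\bar u\Big).
\]
Varying $\omega$, we see that each of the two terms belongs to $\mathcal J$. In particular, taking $a=\chi(\rho)$, we find that $\mathcal J$ contains
\[
Y_0(u)=i\chi(\rho)u,\qquad Y_1(u)=\chi(\rho)e^2\bar u,\qquad Y_2(u)=i\chi(\rho)e^2\bar u .
\]
The fields $Y_0$ show that $\CC_c=\CC\cap C_c^\infty(O)$ is a complex vector space and that $\chi(\rho)\CC\subset\CC_c$. So the computation applies whenever $ae\in\CC_c$. Using it for $a$ and $ia$, we see that multiplication by $a$ and by $\bar a$ preserves $\CC_c$. Thus $\CC_c$ is closed under triple products.

\emph{Step 3: the Laplacian.}
Let $h\in\CC_c$, and take $\chi(\rho)=1$ on $\supp h$. The fields $Y_0,Y_1,Y_2$ and $u\mapsto i\Delta h+F'(u)h$ act pointwise in $x$, so their brackets can be computed pointwise. At each $x\in\supp h$, the fields $Y_0,Y_1,Y_2$ form a basis of $\mathfrak{sl}_2(\R)$ acting on $\C=\R^2$. Its Casimir operator is
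\[
\ad_{Y_1}^2+\ad_{Y_2}^2-\ad_{Y_0}^2 .
\]
The Hamiltonian fields of homogeneous polynomials of degree $n\ge1$ on $\R^2$ form the irreducible representation of dimension $n+1$. The Casimir operator acts on it as multiplication by $n(n+2)$.

The constant field $i\Delta h(x)$ has $n=1$. The field $z\mapsto F'(z)h(x)$ is a directional derivative of the Hamiltonian field $F$, so it is Hamiltonian with $n=2\sigma+1$. Therefore $\mathcal J$ contains both
\[
i\Delta h+F'(u)h\qquad\text{and}\qquad3i\Delta h+(2\sigma+1)(2\sigma+3)F'(u)h .
\]
It follows that $\Delta h\in\CC_c$.

\emph{Step 4: conclusion.}
Consider the set of $h\in H^\infty$ such that $\chi(\rho)h\in\CC_c$ for all $\chi$. It is a complex subspace containing $\Ran Q$. It is also closed under \eqref{eq:ops}: insert a factor $\chi_1(\rho)$ in each argument, with $\chi_1=1$ near $\supp\chi$, and use Steps 2 and 3. So it contains $\G$, and $\la p_1,\chi(\rho)h\ra=0$ for all $h\in\G$. By analyticity, $\rho>0$ almost everywhere. Letting $\chi\uparrow1$ gives $p_1\perp\G$, which proves \eqref{eq:range}.
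\end{proof}

\appendix

\section{Strichartz estimates}\label{app:str}

On a time interval $I$, put
\[
\mathcal S=C(I;H)\cap L^q(I;L^r),\qquad\mathcal N=L^1(I;H)+L^{q'}(I;L^{r'}),\qquad\mathcal V=L^\infty(I;L^{(\sigma+1)/\sigma}).
\]
Elements of $\mathcal V$ take values in the real-linear maps of $\C$. We use two classical estimates. By the Strichartz inequality \cite[Theorem 2.3.3]{Ca}, a solution of $\partial_tw=i\Delta w+f$ satisfies $\|w\|_{\mathcal S}\le C(\|w(t_0)\|+\|f\|_{\mathcal N})$ for $t_0\in I$. By local smoothing \cite{CS,KPV}, for every unit cube $\square$,
\begin{equation}\label{eq:kato}
\int_\R\int_\square|S(t)\phi|^2\,dx\,dt\le CN^{-1}\|\phi\|^2\qquad\text{if }\supp\hat\phi\subset\{|\xi|\ge N\}.
\end{equation}

\begin{lemma}\label{lem:lin}
Let $I=[0,\tau]$ with $\tau\le T$, and let $V\in\mathcal V$, $f\in\mathcal N$ and $w(0)\in H$. The equation $\partial_tw=(i\Delta-\lambda+V)w+f$ has a unique solution in $\mathcal S$, and
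\[
\|e^{\lambda t}w\|_{\mathcal S}\le e^{C(1+\|V\|_{\mathcal V}^m)}\big(\|w(0)\|+\|e^{\lambda t}f\|_{\mathcal N}\big),\qquad C=C(d,\sigma,T).
\]
For $\tau=1$ and $f=Qh$, write $w(1)=(e^{-\lambda}S(1)+K_V)w(0)+A_Vh$. Then $K_V$ and $A_V$ are locally Lipschitz functions of $V$ in operator norm. If $V\in C([0,1];L^{(\sigma+1)/\sigma})$, then $K_V$ is compact.
\end{lemma}

\begin{proof}
The function $e^{\lambda t}w$ solves the undamped equation. On a subinterval $I'$, H\"older's inequality gives $\|Vw\|_{\mathcal N}\le|I'|^{1/m}\|V\|_{\mathcal V}\|w\|_{\mathcal S}$. We split $I$ into at most $C(1+\|V\|_{\mathcal V}^m)$ intervals on which the Duhamel map is a contraction. This gives existence, uniqueness and the bound. Applying the bound to a difference of solutions gives the Lipschitz property.

For compactness, we may now assume that $V$ is bounded with compact support. The operator $K_V$ factors through the map $\phi\mapsto VS(\cdot)\phi$ from $H$ to $L^2(0,1;H)$. On frequencies at most $N$, this map is Hilbert--Schmidt. On the remaining frequencies, its norm is $O(N^{-1/2})$ by \eqref{eq:kato}.
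\end{proof}

We write $J_V(t)$ for the solution operator with $f=0$, and put $\gamma=\min(1,2\sigma)/m$. Note that $\|F'(u)\|_{L^{(\sigma+1)/\sigma}}\le C\|u\|_{L^r}^{2\sigma}\le C\Phi(u)$.

\begin{lemma}\label{lem:stab}
Let $u,u'\in\Y_\tau$, $\tau\le T$, solve \eqref{eq:mild} with forcing terms $\Gamma,\Gamma'\in\Y_\tau$ that vanish at time zero. Put $w=u'-u$ and
\[
M=\sup_{t\le\tau}\big(\Phi(u)+\Phi(u')\big)+\|\Gamma\|_{\Y_\tau}+\|\Gamma'\|_{\Y_\tau},\qquad\eta=\|w(0)\|+\|\Gamma'-\Gamma\|_{\Y_\tau}.
\]
Then $\|u\|_{\Y_\tau}\le CM^{m+1}$. If $\eta\le1$, then with $\Lambda=e^{CM^m}$, for $t\le\tau$ and $s\in[0,1]$,
\begin{gather*}
\|w(t)\|\le\Lambda\eta,\qquad\|F'(u+sw)-F'(u)\|_{\mathcal V}\le\Lambda\eta^\gamma,\\
\|\nabla w(t)-J_{F'(u)}(t)\nabla w(0)\|\le\Lambda\eta^\gamma .
\end{gather*}
Here $C=C(d,\sigma,\lambda,T)$.
\end{lemma}

\begin{proof}
We have $\|F(u)\|_{W^{1,r'}}\le CM\|u\|_{W^{1,r}}$. On an interval of length $cM^{-m}$, the Strichartz inequality for $u-\Gamma$ gives $\|u\|_{L^qW^{1,r}}\le CM+\frac12\|u\|_{L^qW^{1,r}}$. Summing over such intervals proves the first assertion.

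The function $z=w-(\Gamma'-\Gamma)$ solves the equation of Lemma \ref{lem:lin} with the potential $\widetilde V$ of \eqref{eq:diff} and $f=\widetilde V(\Gamma'-\Gamma)$. This gives the bound on $\|w\|$. The bound on $F'$ follows from $\|w\|_{L^r}\le C\|w\|^{1/m}\|w\|_{H^1}^{2/q}$ and the pointwise inequality
\[
|F'(z_1)-F'(z_2)|\le C(|z_1|+|z_2|)^{(2\sigma-1)^+}|z_1-z_2|^{\min(1,2\sigma)} .
\]
Finally, $\partial_jz$ solves the equation of Lemma \ref{lem:lin} with potential $F'(u)$ and
\[
f=(F'(u')-F'(u))\partial_ju'+F'(u)\partial_j(\Gamma'-\Gamma).
\]
The preceding bounds give $\|f\|_{\mathcal N}\le\Lambda\eta^\gamma$, and the last estimate follows after enlarging $C$.
\end{proof}

For a step with shift $h$, we have $\Gamma'-\Gamma=\int_0^te^{-\lambda(t-s)}S(t-s)Qh\,ds$. Hence $\|\Gamma'-\Gamma\|_{\Y_1}\le C\|h\|$.

\section{An auxiliary density result}\label{app:geo}

\begin{proposition}\label{prop:dense}
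Let $d\le3$. Let $\G\ne\{0\}$ be a complex subspace of $H^\infty$ that consists of real-analytic functions and is closed under \eqref{eq:ops}. Let $G$ be the group of pairs $(R,\omega)$ such that $h\circ R=\omega h$ for all $h\in\G$. Then $\G$ is dense in $H_G$.
\end{proposition}

\begin{proof}
Fix $g\in\G\setminus\{0\}$ and put $\rho=|g|^2$. Let $\M$ be the algebra of real-valued analytic functions $f$ with $f\G\subset\G$. It contains the real and imaginary parts of $h\bar g$ for every $h\in\G$. For $f,f'\in\M$ we have
\[
[[\Delta,f],f']=2\nabla f\cdot\nabla f',\qquad\Re(\bar g\,[\Delta,f]g)=\rho\Delta f+\nabla\rho\cdot\nabla f.
\]
Hence
\begin{equation}\label{eq:closed}
\nabla f\cdot\nabla f'\in\M,\qquad\rho\Delta f\in\M .
\end{equation}

Put $N_x=\{\nabla f(x):f\in\M\}$, $k=\max_x\dim N_x\ge1$ and
\[
\Omega=\{x:\rho(x)>0,\ \dim N_x=k\}.
\]
This set is open, and its complement has measure zero. Write $x\sim y$ if $f(x)=f(y)$ for all $f\in\M$. In that case, \eqref{eq:closed} shows that $\nabla f(x)\mapsto\nabla f(y)$ defines a linear isometry $A_{xy}:N_x\to N_y$. In particular, $\Omega$ is a union of equivalence classes. We shall prove:
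\begin{equation}\label{eq:orbit}
\text{if }x,y\in\Omega\text{ and }x\sim y,\text{ then }y=Rx\text{ for some }(R,\omega)\in G .
\end{equation}

This implies the proposition. The group $G$ preserves every $f=(fg)/g$ in $\M$. So it preserves $\Omega$, and it is compact because it preserves the compact set where $\rho$ is maximal. Averaging over $G$ shows that $C_c(\Omega)\cap H_G$ is dense in $H_G$. For $\phi$ in this space, $\phi/g$ is constant on classes by \eqref{eq:orbit}. By the Stone--Weierstrass theorem, it is a locally uniform limit of functions $f_n\in\M+i\M$. Take $\chi\in C_c^\infty(0,\infty)$ with $\chi(\rho)=1$ on $\supp\phi$. Then $\chi(\rho)f_ng\to\phi$ in $H$. Each $\chi(\rho)f_ng$ lies in $\overline\G$, because $\chi(\rho)$ is a uniform limit of polynomials in $\rho$.

\emph{Step 1: straight lines.}
Let $x\sim y$ in $\Omega$ and $v\in N_x$. We claim that
\begin{equation}\label{eq:lines}
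x+v\sim y+A_{xy}v,\qquad\text{and}\qquad v\in N_{x+v}\ \text{ if }x+v\in\Omega .
\end{equation}
Choose $\pi=(f_1,\dots,f_k)\in\M^k$ with independent gradients at $x$, and hence at $y$. Near each of the two points, every $f\in\M$ is an analytic function of $\pi$. Let $\mathsf g=(\nabla f_i\cdot\nabla f_j)$. Differentiation with respect to $\pi_i$ is given by the operator $\sum_j(\mathsf g^{-1})_{ij}\nabla f_j\cdot\nabla$. This operator preserves the ring $\M[1/\det\mathsf g]$, whose elements agree at $x$ and $y$. So the two functions of $\pi$ representing $f$ have the same Taylor series, and they coincide.

Applied to the entries of $\mathsf g$, this shows that $\pi$ is a Riemannian submersion near $x$ and near $y$, onto the same base. Its horizontal spaces are the $N_z$. A geodesic that starts horizontally stays horizontal and projects to a geodesic \cite{ON}. Hence $f(x+tv)=f(y+tA_{xy}v)$ for small $t$, and by analyticity for all $t$. Similarly, for any $f_1',\dots,f_k'\in\M$, the product $v\wedge\nabla f_1'\wedge\dots\wedge\nabla f_k'$ vanishes at $x+tv$ for small $t$, and so for all $t$. This proves \eqref{eq:lines}.

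\emph{Step 2: phases.}
Let $R$ be an isometry that preserves every $f\in\M$. On $\{\rho>0\}$, each quotient $h/g=h\bar g/\rho$ with $h\in\G$ is invariant under $R$. So $h\circ R=\psi h$, where $\psi=(g\circ R)/g$ and $|\psi|=1$. Since $\Delta$ commutes with $R$ and preserves $\G$, we get $\Delta(\psi h)=\psi\Delta h$. Taking $h=g$ and $h=fg$ gives
\begin{equation}\label{eq:phase}
2\nabla\psi\cdot\nabla g+g\Delta\psi=0,\qquad\nabla\psi\cdot\nabla f=0\quad(f\in\M).
\end{equation}
If $\psi$ equals a constant $\omega$ on some open set, then $(R,\omega)\in G$ by analyticity.

Now let $\xi$ generate a one-parameter group of rotations preserving every $f\in\M$. In the same way, $\xi h=i\psi h$ for all $h\in\G$, where $\psi=\xi g/(ig)$ is real and satisfies \eqref{eq:phase}. Multiply the first identity in \eqref{eq:phase} by $\bar g$ and take real parts. Since $\nabla\psi\cdot\nabla\rho=0$, this gives $\Delta\psi=0$. Integrating by parts, we get $\int\chi(\rho)|\nabla\psi|^2=0$ for all $\chi\in C_c^\infty(0,\infty)$. So $\psi$ is locally constant, and by analyticity constant. These rotations therefore belong to $G$, with suitable phases.

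\emph{Step 3: the case $k=d$.}
By \eqref{eq:lines}, the isometry $R(x+v)=y+A_{xy}v$ preserves every $f\in\M$. By \eqref{eq:phase}, $\nabla\psi=0$ on $\Omega$. This proves \eqref{eq:orbit}.

\emph{Step 4: if $k<d$, the classes lie on concentric spheres.}
For $a\in\Omega$, the class $L_a$ is a submanifold of dimension $d-k$ with normal spaces $N_y$. It is compact, since $\rho\to0$ at infinity. Put $D_a(z)=\max_{y\in L_a}|z-y|$.

Let $z\in\Omega$, and let $y$ attain this maximum. Then $z-y\in N_y$, so $y-z\in N_z$ by \eqref{eq:lines}. For $z'\sim z$, the point $z'+A_{zz'}(y-z)$ lies in $L_a$, so $D_a(z')\ge D_a(z)$. Thus $D_a$ is constant on each class in $\Omega$.

The function $D_a(z)^2-|z|^2$ is convex. So $D_a$ has a unique minimizer, which we take as the origin, and every minimizing sequence converges to it. Choose $a_n\in\Omega$ with $a_n\to0$. Since $D_a$ is constant on $L_{a_n}$, these classes shrink to $\{0\}$. Hence $D_{a_n}(z)\to|z|$, and $|z|$ is constant on each class in $\Omega$. In particular $x\in N_x$ for $x\in\Omega$. Comparing norms in \eqref{eq:lines} for small $v$, we also get $A_{xy}x=y$.

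If $k=1$, each class in $\Omega$ is a whole sphere. Then every $f\in\M$ is radial, and Step 2 gives \eqref{eq:orbit}.

\emph{Step 5: the case $d=3$, $k=2$.}
After a dilation, some class in $\Omega$ contains a closed unit-speed curve $c(s)$ on the unit sphere. Put $n=c\times c'$, so that $n'=-\varkappa c'$, where $\varkappa$ is the geodesic curvature. Put
\[
z_t(s)=c(s)\cos t+n(s)\sin t.
\]
The map $A_{c(0)c(s)}$ sends $c(0)$ to $c(s)$ and, by continuity, $n(0)$ to $n(s)$. By \eqref{eq:lines}, $l z_t(s)\sim l z_t(0)$ for all real $l,s,t$.

By analyticity, $z_t(0)\in\Omega$ for all $t\in(0,\pi)$ outside a discrete set. Fix such a $t$. The space $N_{z_t(s)}$ contains $z_t(s)$ and, by \eqref{eq:lines}, $z_t(s)-c(s)$. So it contains $\partial_tz_t(s)$. For every $f\in\M$, the number $\nabla f(z_t(s))\cdot\partial_tz_t(s)=\partial_tf(z_t(s))$ is independent of $s$. By \eqref{eq:closed}, there is therefore one $f_*\in\M$ with $\partial_tz_t(s)=\nabla f_*(z_t(s))$ for all $s$. Thus
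\[
c(s)=z_t(s)\cos t-\nabla f_*(z_t(s))\sin t .
\]
Since $c'\neq0$, the derivative $\partial_sz_t=(\cos t-\varkappa\sin t)c'$ cannot vanish. So the continuous function $\operatorname{arccot}\varkappa$ takes values in a discrete set. Hence $\varkappa$ is constant and $c$ is a circle. The curves $s\mapsto lz_t(s)$ are then the orbits of the rotations about its axis. So every $f\in\M$ is invariant under these rotations, and by Step 2 they belong to $G$, with suitable phases.

Now let $x\sim y$ in $\Omega$. The axis does not meet $\Omega$, since all gradients there are parallel to it. After a rotation, $x$ and $y$ lie in the same meridian half-plane. Let $P=N_x=N_y$ be the plane containing it. Let $\mathbf e\in P$ be the unit normal to the axis pointing into that half-plane, and let $\varrho$ be the distance to the axis. By \eqref{eq:lines}, $f\circ A_{xy}=f$ on $P$ for all $f\in\M$. On the half-plane,
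\[
\Delta f=\Delta_Pf+\varrho^{-1}\mathbf e\cdot\nabla f .
\]
Both $\Delta_Pf$ and, by \eqref{eq:closed}, $\Delta f$ agree at $x$ and $y$. Hence $A_{xy}\mathbf e/\varrho(x)=\mathbf e/\varrho(y)$, and so $A_{xy}\mathbf e=\mathbf e$.

Thus either $y=x$, or $y=Rx$, where $R$ is the reflection in the plane through $0$ perpendicular to the axis and $R$ preserves every $f\in\M$. In the latter case $R$ commutes with the rotations, so $\psi=(g\circ R)/g$ is rotation invariant. Together with \eqref{eq:phase}, this gives $\nabla\psi=0$ on $\Omega$. This proves \eqref{eq:orbit}.
\end{proof}

\end{document}
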